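\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\HH{{\mathbb H}}
\newcommand\DD{{\mathcal D}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}

\title[A counterexample to the Ahlfors--Grunsky conjecture]
{A counterexample to the Ahlfors--Grunsky conjecture\\
and a gap between the locally univalent\\ Bloch constant and Landau's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a simply connected Riemann surface spread over the plane that contains
no schlicht disc of radius greater than one. By Bloch's theorem it is
hyperbolic, and Bloch's constant measures how large its conformal radius can
be. Ahlfors and Grunsky conjectured in 1937 that the extremal surface is the
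regular one, simply branched over the triangular lattice. We disprove this:
Bloch's constant is strictly smaller than their value $0.4718\ldots$. The
counterexample is obtained by cutting their surface along a single straight
line and sliding one side. We also prove that the locally univalent Bloch
constant is strictly smaller than Landau's constant.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

An open simply connected Riemann surface is conformally equivalent either to
the plane $\C$ or to the upper half-plane $\HH$, and is accordingly called
\emph{parabolic} or \emph{hyperbolic}. The surface is \emph{spread over the
plane} when a nonconstant holomorphic map from it to $\C$ has been chosen.
The pullback of the Euclidean metric is then flat, except at the critical
points, which carry atoms of negative curvature. The type problem asks how
this geometry governs the conformal structure; see \cite{E} for a survey.

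The classical expectations were drawn from regularly ramified surfaces, all
of whose sheets look alike. They led Nevanlinna \cite{N} to ask, for surfaces
over the sphere, whether the average amount of branching decides the type.
Teichm\"uller \cite{T} refuted one half of this statement. Benjamini,
Merenkov and Schramm \cite{BMS} refuted the other, with a parabolic surface
of negative average curvature modelled on a tree. A uniform hypothesis on the
branching does force hyperbolicity, by Bloch's theorem \cite{Bl}. Our subject
is the quantitative form of that criterion. It turns out that here, too, the
regular surface gives the wrong answer.

A hyperbolic surface spread over the plane is given by a nonconstant
holomorphic function $f:\HH\to\C$. Its \emph{conformal radius} at $z$ is
$$
r_f(z)=2\,(\im z)\,|f'(z)|.
$$
This equals $|(f\circ T)'(0)|$, where $T$ is a conformal map of the unit disc
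onto $\HH$ with $T(0)=z$. A disc in $\C$ is \emph{schlicht} for $f$ if it
carries a holomorphic branch of $f^{-1}$. Let $b(f)$ be the supremum of the
radii of the schlicht discs.

\begin{definition}
Bloch's constant $B$ is the infimum of $b(f)/r_f(z)$ over all $f$ and all $z$
with $f'(z)\ne0$. For $m\in\{1,2,\dots,\infty\}$, the constant $B_m$ is the
same infimum, taken over those $f$ for which every zero of $f'$ has order at
least $m$. Landau's constant $L$ is defined like $B$, with $b(f)$ replaced by
the inradius of the domain $f(\HH)$.
\end{definition}

Thus $B_1=B$, and $B_\infty$ is the \emph{locally univalent Bloch constant}.
Bloch's theorem says that $B>0$. By the Schwarz lemma, only universal
covering maps of plane domains need be considered in the definition of $L$.
For such maps $b(f)$ is the inradius of the image, so $B\le B_\infty\le L$.

The standard upper bounds come from the following surfaces. Take an
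equilateral hyperbolic triangle in $\HH$ with angles $\pi/(3m+3)$, an ideal
one if $m=\infty$. Map it conformally, vertices to vertices, onto a Euclidean
equilateral triangle of circumradius $1$, and continue the map by reflection.
The resulting function $f$ sends a tiling of $\HH$ to the equilateral tiling
of $\C$. It is a covering over the complement of the lattice $\Lambda$ of
vertices. Every preimage of a point of $\Lambda$ has local degree $m+1$, and
for $m=\infty$ the lattice is omitted. Hence $b(f)=1$. The conformal radius
has the same value at the centers of all the tiles. Denote this value by
$1/A_m$. Then $B_m\le A_m$ and $L\le A_\infty$, and by \cite{AG,R},
$$
A_1=\frac{\Gamma(1/3)\,\Gamma(11/12)}{\Gamma(1/4)\sqrt{1+\sqrt3}}
=0.4718\ldots,\qquad
A_\infty=\frac{\Gamma(1/3)\,\Gamma(5/6)}{\Gamma(1/6)}=0.5432\ldots.
$$
The constants and examples for general $m$ were studied by Minda \cite{M}.

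\medskip\noindent{\bf The Ahlfors--Grunsky Conjecture \cite{AG}.}
Bloch's constant is equal to $A_1$.
\medskip

Ahlfors \cite{A} proved that $B\ge\sqrt3/4=0.4330\ldots$. Bonk \cite{Bo}
raised this bound by $10^{-14}$, and Chen and Gauthier \cite{CG} by
$2\cdot10^{-4}$. We know of no earlier improvement of the upper bound.
Yanagihara \cite{Y} and Baernstein and Vinson \cite{BV} supported the
conjecture by proving local minimality under restricted classes of
variations. In Section~\ref{S:counter} we use a variation which treats
different sheets differently, and obtain the following.

\begin{theorem}\label{T:AG}
For every $m\in\{1,2,\dots,\infty\}$ we have $B_m<A_m$. In particular, the
Ahlfors--Grunsky conjecture is false.
\end{theorem}

Rademacher \cite{R} conjectured that $L=A_\infty$, and our results leave this
open. In Section~\ref{S:landau} we show that an extremal function for
Landau's problem, whatever it may be, can be improved among locally univalent
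functions.

\begin{theorem}\label{T:L}
$B_\infty<L$.
\end{theorem}

We do not estimate the size of the gap in either theorem.

\section{Counterexample}\label{S:counter}

If the apex of an equilateral triangle is moved a distance $t$ parallel to
the base, the circumradius changes only by $O(t^2)$. So a row of triangles
can be sheared at no first order cost in $b(f)$. In the plane nothing is
gained to first order either, because the center of every triangle lies on a
line of symmetry perpendicular to the row. On the simply connected surface,
however, we may shear just one of the rows that lie over a given row of the
plane. Most of the symmetries are then lost, and we shall see that the
conformal radius at some center changes to first order.

Fix $m$, and let $f$ be the function defining $A_m$. Place $\Lambda$ so that
its rows lie on the lines $\im w\in\frac32\mathbb Z$; neighboring lattice
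points are $\sqrt3$ apart. Let $S$ be one component of the preimage of the
strip $\frac12\le\im w\le1$. Then $f$ maps $S$ homeomorphically onto this
strip. The set $\HH\setminus S$ has two components: $U_0$, bordering on the
lower edge of $S$, and $U_1$, bordering on the upper edge.

By a \emph{half-disc} we mean the intersection of $\HH$ with an open disc
centered on $\R$. Each $U_j$ contains a half-disc. To see this, take a tile
crossed by $S$. The midpoints of two of its sides lie over the line
$\im w=\frac34$, and the hyperbolic half-turns about these midpoints preserve
$S$. Their product is a hyperbolic M\"obius transformation, which acts on $S$
with compact quotient. Thus the two ends of $S$ converge to two distinct
points of $\R\cup\{\infty\}$, and each $U_j$ borders on one of the arcs
between these points.

Let $V=0$ on $U_0$, $V=2\im f-1$ on $S$, and $V=1$ on $U_1$. For small real
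$t$, set
$$
F_t=f+tV.
$$
This map is quasiregular. Its Beltrami coefficient is
$\frac{it}{1-it}\,\overline{f'}/f'$ on $S$ and zero elsewhere. Therefore
$F_t=f_t\circ\varphi_t$, where $\varphi_t$ is a quasiconformal homeomorphism
of $\HH$ and $f_t$ is holomorphic. The critical points of $f_t$ have the same
local degrees as those of $f$, so $f_t$ competes in the definition of $B_m$.
One of the functions $f_t$ will be the counterexample.

We first bound $b(f_t)$. Suppose that the surface of a function is tiled by
Euclidean triangles whose vertices are critical points or are missing from
the surface. A schlicht disc centered at a point $p$ of such a triangle has
radius at most the distance from $p$ to the nearest vertex. If the vertices
are $a_1,a_2,a_3$ and $p$ has barycentric coordinates
$\lambda_1,\lambda_2,\lambda_3$, then
\begin{equation}\label{E:bary}
\min_i|p-a_i|^2\le\sum_i\lambda_i|p-a_i|^2
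=\sum_{i<j}\lambda_i\lambda_j|a_i-a_j|^2\le\max_i|a_i-O|^2
\end{equation}
for every point $O$. This holds in $\R^3$ as well as in the plane. In
particular, the radius of the disc is at most the circumradius of the
triangle.

The row of tiles containing $S$ is mapped by $F_t$ homeomorphically onto the
strip $0\le\im w\le\frac32$, without the vertices if $m=\infty$. The lower
vertices stay in place and the upper ones move by $t$. Divide this strip into
straight triangles by joining the same pairs of vertices as before. Each has
base $\sqrt3$ and height $\frac32$, and its apex is displaced by $|t|$, so its
circumcenter is at distance $\frac12+\frac13t^2$ from the base. All the other
tiles are still mapped onto equilateral triangles of circumradius $1$. Hence
\begin{equation}\label{E:b}
b(f_t)^2\le\tfrac34+\bigl(\tfrac12+\tfrac13t^2\bigr)^2=1+O(t^2).
\end{equation}

Next we compute the change in the conformal radius, in a generality that will
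also serve in Section~\ref{S:landau}. Let $f$ be any nonconstant holomorphic
function on $\HH$. Let $F_t$, $|t|\le1/M$, be quasiregular maps such that
$F_t=f+tV+o(t)$ locally uniformly, and whose Beltrami coefficients $\mu_t$
satisfy, for some $\nu$,
\begin{equation}\label{E:mu}
\|\mu_t\|_\infty\le\tfrac12,\qquad\|\nu\|_\infty\le M,\qquad
\|\mu_t-t\nu\|_\infty\le Mt^2.
\end{equation}
Extend $\mu_t$ to $\C$ by $\mu_t(\bar z)=\overline{\mu_t(z)}$. Let
$\varphi_t$ be the quasiconformal homeomorphism of $\C$ with this coefficient
that fixes $0$ and $1$. It preserves $\HH$, and
$f_t=F_t\circ\varphi_t^{-1}$ is holomorphic.

By the Ahlfors--Bers theorem \cite{AB}, a homeomorphism normalized in this way
depends holomorphically on its Beltrami coefficient. Those with coefficients
of norm at most $\frac34$ form a compact family. Cauchy's estimates therefore
give
$$
\varphi_t(z)=z+t\,v(z)+O(t^2)
$$
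on compact subsets of $\C$, with a constant depending only on $M$ and the
compact set. They also show that $v$ belongs to a locally bounded
equicontinuous family depending only on $M$. The function $v$ is real on
$\R$. Since $f_t\to f$ and $f_t\circ\varphi_t=F_t$, we have
$f_t=f+t(V-f'v)+o(t)$ locally uniformly. Consequently,
\begin{equation}\label{E:hol}
V-f'v\quad\text{is holomorphic in }\HH.
\end{equation}

Call a subdomain of $\HH$ \emph{rigid} if on it each $F_t$ is $f$ followed by
an orientation preserving isometry of $\C$. On a rigid domain,
$V=\tau+i\omega f$ with constants $\tau\in\C$ and $\omega\in\R$, the functions
$\varphi_t$ and $v$ are holomorphic, and
$|f_t'\circ\varphi_t|\,|\varphi_t'|=|f'|$. Hence, on such a domain,
\begin{equation}\label{E:var}
r_{f_t}\bigl(\varphi_t(z)\bigr)=r_f(z)\bigl(1+t\,\DD v(z)+O(t^2)\bigr),
\qquad\text{where}\quad\DD v=\frac{\im v}{\im z}-\re v'.
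\end{equation}
For given $M$, the error is uniform as long as $z$ stays in a compact subset
of $\HH$ and the rigid domain contains a disc of fixed radius about $z$.

The main point is that $\DD v$ cannot vanish too often.

\begin{lemma}\label{L:main}
Let $f$ be nonconstant and holomorphic in $\HH$, and let $v$ be continuous in
$\C$ and real on $\R$. Let $V$ be a function on a domain $U\subset\HH$ such
that $V-f'v$ is holomorphic. For $j=0,1$, let $U_j\subset U$ be a domain on
which $v$ is holomorphic and $V=\tau_j+i\omega_jf$, with $\omega_j$ real.
Suppose that $U_j$ contains a half-disc, and that the zeros of $\DD v$ in
$U_j$ accumulate at every point of its diameter. Then there is a real
polynomial $q$ of degree at most $2$ such that
\begin{equation}\label{E:ode}
q\,f'=(\tau_1-\tau_0)+i(\omega_1-\omega_0)f\qquad\text{in }\HH.
\end{equation}
If $(\tau_0,\omega_0)\ne(\tau_1,\omega_1)$, then $f(\HH)$ is invariant under
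a nontrivial one-parameter group of translations or rotations.
\end{lemma}

\begin{proof}
By reflection, $v$ extends holomorphically across the diameter. Its Taylor
coefficients at a point $x$ of the diameter are real, so, locally uniformly
in $x$,
\begin{align*}
\im v(x+iy)&=v'(x)\,y-\tfrac16v'''(x)\,y^3+O(y^5),\\
\re v'(x+iy)&=v'(x)-\tfrac12v'''(x)\,y^2+O(y^4).
\end{align*}
Thus $\DD v(x+iy)=\frac13v'''(x)\,y^2+O(y^4)$. The hypothesis on the zeros
gives $v'''=0$ on the diameter. Hence $v$ coincides on $U_j$ with a real
polynomial $q_j$ of degree at most $2$.

Each of the two functions $\tau_j+i\omega_jf-q_jf'$ is holomorphic in $\HH$
and agrees with $V-f'v$ on $U_j$, hence on all of $U$. They are therefore
equal, which is \eqref{E:ode} with $q=q_1-q_0$. The vector field $q$
generates a group of automorphisms of $\HH$. By \eqref{E:ode}, $f$ carries
this flow to the flow of the field $(\tau_1-\tau_0)+i(\omega_1-\omega_0)w$,
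which proves the last assertion.
\end{proof}

We return to the sheared surface, for which $U_0$ and $U_1$ are rigid. The
centers of the tiles accumulate at every point of $\R$, because the tiles
have finite area and are permuted transitively by a reflection group. Suppose
that $\DD v$ vanishes at all the centers in $U_0\cup U_1$. Then
Lemma~\ref{L:main}, with $U=\HH$, gives $qf'=1$. For finite $m$ this is
impossible, since $f'$ has zeros. For $m=\infty$ it is impossible, since
$\C\setminus\Lambda$ is not invariant under all horizontal translations.

So $\DD v(z)\ne0$ at some center $z\in U_0\cup U_1$. At this point
\eqref{E:b} and \eqref{E:var} give
$$
B_m\le\frac{b(f_t)}{r_{f_t}(\varphi_t(z))}
\le A_m\bigl(1-t\,\DD v(z)+O(t^2)\bigr).
$$
The right side is less than $A_m$ when $t$ is small and has the sign of
$\DD v(z)$. This proves Theorem~\ref{T:AG}.

\section{A locally univalent example}\label{S:landau}

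We now deform an extremal function for Landau's problem. Such a function
exists. Indeed, take a minimizing sequence with $f(i)=0$ and $r_f(i)=1/L$. By
Bloch's theorem the functions $r_f$ are uniformly bounded, so a subsequence
converges. By Hurwitz's theorem the image $\Omega$ of the limit has inradius
at most $1$. Passing to the universal covering does not decrease the
conformal radius. We obtain a covering map $f:\HH\to\Omega$ such that
$\Omega$ has inradius $1$ and $r_f=1/L$ on the whole orbit
$Z=f^{-1}(f(i))$ of the covering group.

Put $E=\C\setminus\Omega$ and $d(w)=\dist(w,E)$, so that $d\le1$. We know
very little about $E$, and we do not assume that it is discrete. To apply
Lemma~\ref{L:main} we need two things: that $Z$ is large enough, and a
substitute for the shear.

\begin{lemma}\label{L:orbit}
The orbit $Z$ accumulates at every point of $\R$. In particular, $f$ is not
injective in any half-disc.
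\end{lemma}

\begin{proof}
We first show that a bounded part of $E$ can be thinned out cheaply. The
argument is in the spirit of Dudley's approximation of convex bodies by
polytopes \cite{D}. Let $Q$ be an open disc and $2Q$ the concentric disc of
twice the radius. We claim that there are finite sets $N_\delta\subset E$,
with $|N_\delta|=o(1/\delta)$ as $\delta\to0$, such that every point of the
plane is within $1+\delta$ of the closed set
$E_\delta=(E\setminus2Q)\cup N_\delta$.

We need only consider pairs $(w,a)$ with $a\in E\cap2Q$ and $|w-a|=d(w)$. Fix
$\eta>0$. A finite $\eta$-dense subset of $E\cap2Q$ takes care of the pairs
with $d(w)\le1-\eta$. For the other pairs, the midpoint $(w+a)/2$ lies in the
compact set
$$
Y_\eta=\bigl\{y:\ \dist(y,2Q)\le1,\ \tfrac12(1-\eta)\le d(y)\le\tfrac12\bigr\}.
$$
A grid of squares of side $s$ has $(\area Y_\eta+o(1))/s^2$ squares meeting
$Y_\eta$. For each square that contains such a midpoint, choose one
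corresponding pair $(w',a')$ and keep the point $a'$. If the midpoint of
$(w,a)$ lies in the same square, then, since $|w'-a|\ge|w'-a'|$,
$$
|w-a'|^2-|w-a|^2\le2\langle w-w',a-a'\rangle
\le\tfrac12\bigl|(w+a)-(w'+a')\bigr|^2\le4s^2.
$$
Thus $|w-a'|\le1+2s^2$. With $\delta=2s^2$ we have kept at most
$(2\area Y_\eta+o(1))/\delta$ points. As $\eta\to0$, the sets $Y_\eta$
decrease to a subset of $\{d=\frac12\}$. This level set has zero area, because
$|\nabla d|=1$ almost everywhere in $\Omega$. The claim follows.

Let $\Omega_\delta$ be the component of $\C\setminus E_\delta$ that contains
$\Omega$, and assume that $Q$ meets $\Omega$. Write $\sigma_G$ for the density
of the hyperbolic metric of curvature $-1$ on a domain $G$. Let $\sigma$ be
this density for $2Q\setminus N_\delta$, which is a subdomain of
$\Omega_\delta$. In the sense of distributions on $2Q$, the Laplacian of
$\log\sigma$ is $\sigma^2$ minus an atom of mass $2\pi$ at each puncture. Also
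$\sigma_{2Q}\le\sigma\le2/\dist(\,\cdot\,,N_\delta\cup\partial(2Q))$. Testing
against a fixed smooth cutoff $0\le\chi\le1$, equal to $1$ on $Q$ and
compactly supported in $2Q$, we get
\begin{equation}\label{E:area}
\int_Q\sigma_{\Omega_\delta}^2\le\int\chi\,\sigma^2
\le2\pi|N_\delta|+\int|\Delta\chi|\,|\log\sigma|
=O\bigl(1+|N_\delta|\bigr)=o(1/\delta).
\end{equation}

Consider the function $u=\log(\sigma_\Omega/\sigma_{\Omega_\delta})\circ f\ge0$
on $\HH$. The inradius of $\Omega_\delta$ is at most $1+\delta$, so the
definition of $L$ gives $u(i)\le\log(1+\delta)\le\delta$. The hyperbolic
Laplacian of $u$ is $1-e^{-2u}\le2u$. Hence the mean $\bar u(R)$ of $u$ over
the hyperbolic circle of radius $R$ about $i$ satisfies
$(\bar u'\sinh R)'\le2\bar u\sinh R$. The function $\cosh R$ satisfies this
with equality, and it follows that $\bar u/\cosh R$ is nonincreasing. So
$\bar u(R)\le\delta\cosh R$. Integrating with respect to hyperbolic area over
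the disc $H_R$ of radius $R$ about $i$, we obtain
\begin{equation}\label{E:defect}
\int_{H_R}(1-e^{-2u})\le2\pi\delta\sinh^2R\le2\delta\,e^{2R}.
\end{equation}

Now suppose that the lemma is false. The covering group then acts freely and
discontinuously near some real point, so $f$ is injective in a half-disc. A
univalent function has finite angular limits almost everywhere. We can
therefore choose $Q$ and a set of geodesic rays from $i$, of positive angular
measure, that are mapped into $Q$ and that lie in the half-disc beyond a
fixed distance. The parts of these rays beyond that distance fill a subset
$W_R$ of $H_R$ of area at least $c\,e^R$ for large $R$, where $c>0$. Since $f$
is injective on $W_R$, the integral of $e^{-2u}$ over $W_R$ is at most the
left side of \eqref{E:area}. Adding \eqref{E:defect}, we find
$$
c\,e^R\le o(1/\delta)+2\delta\,e^{2R}.
$$
This fails for $e^R=c/(4\delta)$ when $\delta$ is small.
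\end{proof}

The substitute for the shear will be built on Delaunay triangles, which are
also the tool used for the spherical Bloch problem in \cite{BE}. A
\emph{Delaunay triangle} of $E$ has its vertices in $E$ and its open
circumscribed disc in $\Omega$. For $p\in\Omega$, the \emph{cell} $C(p)$ is
the convex hull of the points of $E$ nearest to $p$. We recall three
elementary facts.
\begin{enumerate}
\item Every $w\in\Omega$ lies in a cell. Indeed, $w\in C(p)$ whenever $p$
maximizes $d(p)^2-|p-w|^2$, since otherwise a small displacement of $p$
would increase this quantity.
\item If $d(p)=1$, then $p\in C(p)$. This is the case $w=p$ of the previous
statement.
\item Two different cells that meet in $\Omega$ meet exactly along a common
side, where a cell which is a segment counts as its own side. Indeed, the two
cells lie in opposite closed half-planes bounded by the line through the
intersection points of their circles.
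\end{enumerate}

Since $r_f$ is bounded, $f$ is a normal function. If a nonconstant normal
function has a limit along a curve that leaves every compact subset of $\HH$,
then the curve ends at a single boundary point, and the limit is the angular
limit there \cite[\S9.1]{P}. Consider an open segment in $\Omega$ whose
endpoints are in $E$. By the above, each of its lifts is a crosscut of $\HH$
with two distinct ends, and so has a half-disc on either side. Moreover, ends
lying over different points of $E$ are different.

\begin{lemma}\label{L:start}
Either some Delaunay triangle has circumradius less than $1$, or there are two
Delaunay triangles with a common side and disjoint interiors.
\end{lemma}

\begin{proof}
Suppose not. Then every two-dimensional cell is a triangle of circumradius $1$
that contains its circumcenter. Such a triangle fits in no disc of radius less
than $1$. If there is a triangular cell, call it $K$ and let $e$ be a side of
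$K$ shorter than $2$. Otherwise let $e$ be any cell that is a segment. Let $J$
be a short open segment starting perpendicularly from the midpoint $w$ of $e$,
and pointing away from $K$ if $K$ exists.

As $w'\in J$ tends to $w$, the cells containing $w'$ converge to $e$. Indeed,
any Hausdorff limit of them contains $w$ and is spanned by vertices of a single
cell, so it is $e$ or $K$. It cannot be $K$, because cells close to $K$ would
meet the interior of $K$. Thus, if $J$ is short enough, each point of $J$ lies
in just one cell, and this cell is a segment crossing $J$. By compactness
again, the segment depends continuously on the point.

Take a closed subsegment $J'\subset J$. The open segments through its points
give a continuous injection $J'\times(0,1)\to\Omega$, which is proper. Lift it
to $\HH$. The image is closed, and the image of the interior is open, so the
lift fills the region between the two extreme crosscuts. These crosscuts have
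at least three different ends, and hence the region contains a half-disc. But
$f$ is injective in this region, contrary to Lemma~\ref{L:orbit}.
\end{proof}

Let $P$ be the triangle, or the union of the two triangles, given by
Lemma~\ref{L:start}. We can vary the shapes of the triangles of $P$ smoothly
with a real parameter $t$, keeping them glued together, so that
\begin{itemize}
\item the circumradii remain at most $1$;
\item two sides $e_0,e_1$ of $P$ keep their lengths;
\item the angle between $e_0$ and $e_1$ has nonzero derivative at $t=0$.
\end{itemize}
For a triangle of circumradius less than $1$, just open one of its angles.
Otherwise we have triangles $abc$ and $abc'$ of circumradius $1$, with angles
$(\alpha,\beta,\gamma)$ and $(\alpha',\beta',\gamma')$ at the respective
vertices, and $\sin\gamma=\sin\gamma'$. Keep both circumradii equal to $1$,
and give the first triangle the angles $(\alpha-t,\beta,\gamma+t)$. If
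$\gamma'=\gamma$, give the second the angles $(\alpha'-t,\beta',\gamma'+t)$,
and let $e_0=ac$, $e_1=ac'$. The angle between these sides is
$\alpha+\alpha'-2t$. If instead $\gamma'=\pi-\gamma$, give the second the
angles $(\alpha',\beta'+t,\gamma'-t)$, and let $e_0=ac$, $e_1=c'b$. The angle
between these sides is $\alpha-\beta'-2t$.

On each triangle $K$ of $P$, the varying metric has the form
$|\cdot|^2+t\,h_K+O(t^2)$, where $h_K$ is a quadratic form. No side ever
becomes longer than $2$, so $h_K$ vanishes along any side of length $2$. Hence
there is a constant $M_0$ such that, for every $\rho\ge1$, every side $ab$ of
$K$ satisfies
\begin{equation}\label{E:inv}
|h_K(a-b)|\le M_0\,|a-b|^2\sqrt{4\rho^2-|a-b|^2}.
\end{equation}

The remaining sides of $P$ may change in length, and we must pass this change
on to the rest of the surface. We do so for discrete approximations of $E$,
with uniform bounds. Let $E_k\subset E$ be a locally finite set that is
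$1/k$-dense in $E$ and contains the vertices of $P$. The inradius of
$\C\setminus E_k$ is at most $\rho=\rho_k=1+1/k$. Let
$f_k:\HH\to\C\setminus E_k$ be the covering map with $f_k(i)=f(i)$ and
$f_k'(i)/f'(i)>0$. Then $f=f_k\circ g_k$, where $g_k:\HH\to\HH$ is holomorphic
and fixes $i$. By the definition of $L$ we have $1/\rho_k\le g_k'(i)\le1$.
Therefore $g_k$ tends to the identity and $f_k\to f$, locally uniformly.

Subdivide the cells of $E_k$ by diagonals, so as to obtain a triangulation of
the plane that includes the triangles of $P$. All circumradii are at most
$\rho$. Lift this triangulation by $f_k$. Every lifted side separates $\HH$,
so the dual graph is a tree. Fix a lift $\widetilde P$ under $f$ of $P$ minus
its vertices, and use $g_k(\widetilde P)$ as the root of the tree.

We define $h_K$ on the other lifted triangles, moving away from the root.
Suppose that we enter $K$ through a side on which the value of the form is
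already prescribed and satisfies \eqref{E:inv}. Place $K$ in $\R^3$ with its
vertices on the sphere of radius $\rho$ about the origin. Each side $ab$ then
has $|a+b|=\sqrt{4\rho^2-|a-b|^2}$. A vector $n\in\R^3$ determines a quadratic
form on the plane of $K$ by the rule
\begin{equation}\label{E:h}
h_K(a-b)=\langle n,a+b\rangle\,|a-b|^2\qquad\text{for each of the three sides }ab.
\end{equation}
Choose the shortest $n$ that gives the prescribed value on the entrance side.
Then $|n|\le M_0$, so \eqref{E:inv} holds on the other two sides as well, and
the construction continues. Beyond the sides $e_0$ and $e_1$ of the root we
always have $n=0$.

These forms have two properties. First, they are uniformly bounded, however
thin $K$ may be. Identify the plane of $K$ with $\C$ so that the vertices are
$Rx,Ry,Rz$, where $R\le\rho$ and $|x|=|y|=|z|=1$. A unit vector $\xi$ along the
side from $Rx$ to $Ry$ satisfies $\xi^2=-xy$, and so
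$x+y=x+y+z+xyz\,\bar\xi^2$. The right side is symmetric in $x,y,z$. It follows
that, for all unit vectors $\xi$,
$$
h_K(\xi)=c_0+R\,\re\Bigl(\overline{n'}\,\bigl(x+y+z+xyz\,\bar\xi^2\bigr)\Bigr),
$$
where $n'$ is the projection of $n$ on the plane and $|c_0|\le2\rho|n|$. Thus
$|h_K(\xi)|\le6\rho M_0\le12M_0$.

Second, in the metric $|\cdot|^2+t\,h_K$, every point of $K$ is within
$\sqrt{\rho^2+Ct^2}$ of a vertex, where $C$ is independent of $K$ and $k$. To
see this, let $W(x)=\langle n,x\rangle x-\rho^2n$ for $x\in\R^3$. This field is
tangent to the sphere and has length at most $\rho^2M_0$ there. For $a,b$ on
the sphere,
$$
2\bigl\langle a-b,W(a)-W(b)\bigr\rangle=\langle n,a+b\rangle\,|a-b|^2.
$$
By \eqref{E:h}, the new side lengths of $K$ are at most the mutual distances of
the three points $a+tW(a)$. These points are within
$\sqrt{\rho^2+\rho^4M_0^2t^2}$ of the origin, and the assertion follows from
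\eqref{E:bary}. For the triangles of the root it follows from \eqref{E:bary}
and the bound on their circumradii.

Now give each triangle $K$ the metric $|\cdot|^2+t\,h_K$, for small $t$.
Adjacent triangles assign the same length to their common side. Since the dual
graph is a tree, we can lay the new triangles out in the plane one after
another, starting from the side $e_0$ of the root, which we keep in place. This
defines a local homeomorphism $F_{k,t}:\HH\to\C$ that is an affine function of
$f_k$ on each triangle and depends smoothly on $t$. By the first property,
\eqref{E:mu} holds with $M$ independent of $k$. Let
$V_k,\varphi_{k,t},v_k,f_{k,t}$ be the associated functions from
Section~\ref{S:counter}. Then $f_{k,t}$ is locally univalent, and by the second
property,
\begin{equation}\label{E:bk}
b(f_{k,t})^2\le\rho_k^2+Ct^2.
\end{equation}
The parts $U_{0,k}$ and $U_{1,k}$ of $\HH$ that lie beyond the sides $e_0$ and
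$e_1$ of the root are rigid. We have $V_k=0$ on the first and
$V_k=\tau+i\omega f_k$ on the second. The constants $\tau$ and $\omega$, and
the function $V_k\circ g_k$ on $\widetilde P$, are determined by the variation
of $P$ alone. Also $\omega\ne0$, because the angle between $e_0$ and $e_1$
changes.

Finally, we let $k\to\infty$. Let $\tilde e_j$ be the side of $\widetilde P$
over $e_j$, and let $U_j$ be the part of $\HH$ beyond it. Each $U_j$ contains a
half-disc. Let $U$ be the domain formed by $U_0$, $U_1$, $\tilde e_0$,
$\tilde e_1$ and the interior of $\widetilde P$.

Every compact subset of $U_j$ is mapped by $g_k$ into $U_{j,k}$ for large $k$.
Indeed, suppose that $g_k(z)=g_k(z')$, where $z$ lies in a given compact subset
of $\HH$ and $z'\in\tilde e_j$. Then $f(z')=f(z)$, which confines $z'$ to a
compact set, and so $z=z'$ for large $k$. Thus an arc that crosses
$\tilde e_j$ once is mapped to an arc that crosses $g_k(\tilde e_j)$ once. It
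follows that $V_k\circ g_k$ is eventually equal, on each compact subset of $U$,
to a fixed function $V$. This function is $0$ on $U_0$ and $\tau+i\omega f$ on
$U_1$.

Pass to a subsequence along which $v_k$ converges locally uniformly in $\C$ to
a function $v$. Then $v$ is continuous, real on $\R$, and holomorphic in
$U_0\cup U_1$. By \eqref{E:hol}, the function $V-f'v$ is holomorphic in $U$.

Assume now that $B_\infty=L$. Take $z\in Z\cap(U_0\cup U_1)$ and put
$z_k=g_k(z)$. The Schwarz lemma gives $r_{f_k}(z_k)\ge r_f(z)=1/L$. On the
other hand, the conformal radius of $f_{k,t}$ is everywhere at most
$b(f_{k,t})/B_\infty$. So \eqref{E:var} and \eqref{E:bk} yield
$$
1+t\,\DD v_k(z_k)+O(t^2)\le\sqrt{\rho_k^2+Ct^2},
$$
with an error term that is uniform for large $k$. In the limit,
$t\,\DD v(z)\le O(t^2)$ for small $t$ of both signs, and hence $\DD v(z)=0$.

By Lemma~\ref{L:orbit}, all the hypotheses of Lemma~\ref{L:main} now hold.
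Therefore $\Omega$ is invariant under a one-parameter group of translations or
rotations. Being a domain of finite inradius, it is a strip, a disc, a
punctured disc or an annulus. Its covering group is then trivial or cyclic, so
$Z$ has at most two limit points. This contradicts Lemma~\ref{L:orbit}, and
Theorem~\ref{T:L} is proved.

\end{document}
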